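\documentclass[12pt,leqno,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\numberwithin{equation}{para}

\newcommand\Hg{\mathrm{Hg}}
\newcommand\vol{\operatorname{vol}}
\newcommand\voct{V_{\mathrm{oct}}}
\newcommand\HH{\mathbb{H}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\tN{\widetilde N}
\newcommand\tQ{\widetilde Q}
\newcommand\bn{\mathbf{n}}

\begin{document}

\title[Volume and Heegaard genus]{Volume and Heegaard genus of hyperbolic
$3$-manifolds with geodesic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a compact, orientable hyperbolic $3$-manifold bounded by a totally
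geodesic surface of genus $2$. DeBlois and Shalen showed that Heegaard genus at
least $5$ forces the volume of $N$ above $6.89$, and later above
$2\voct=7.32\ldots$. We raise this bound to $10.6$, and show that Heegaard genus
$4$ already forces the volume above $9.1$. With no hypothesis on Heegaard genus,
we prove that if $N$ has volume at most $7.34$ then it has an ideal triangulation
with at most four tetrahedra. By the census of Frigerio--Martelli--Petronio,
exactly fourteen such manifolds therefore have volume at most $2\voct$, and the
second smallest volume is $7.1075\ldots$. The proofs rest on a Gauss--Bonnet
formula for the volume in terms of the level surfaces of the distance to
$\partial N$.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic $3$-manifold of small volume is expected to be topologically simple.
This paper makes that expectation quantitative for compact manifolds with totally
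geodesic boundary. All manifolds are connected, $\Hg(N)$ is the Heegaard genus of
$N$, and $\voct=3.6638\ldots$ is the volume of the regular ideal octahedron.

\begin{theorem}\label{five}
Let $N$ be a compact, orientable hyperbolic $3$-manifold whose boundary is
connected, totally geodesic, and of genus $2$. If $\Hg(N)\ge5$, then
$\vol(N)>10.6$.
\end{theorem}

The same method applies one genus lower, and to any boundary.

\begin{theorem}\label{four}
Let $N$ be a compact, orientable hyperbolic $3$-manifold with non-empty totally
geodesic boundary. If $\Hg(N)\ge4$, then $\vol(N)>9.1$.
\end{theorem}

Our third result has no topological hypothesis.

\begin{theorem}\label{small}
Let $N$ be a compact, orientable hyperbolic $3$-manifold with non-empty totally
geodesic boundary. If $\vol(N)\le7.34$, then $N$ has an ideal triangulation with
at most four tetrahedra.
\end{theorem}

Kojima and Miyamoto \cite{KM} proved that the least volume of a compact
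hyperbolic $3$-manifold with geodesic boundary is $6.45\ldots$, and Miyamoto
\cite{Miy} found the least volume for each boundary genus. Under the hypotheses
of Theorem \ref{five}, DeBlois and Shalen obtained the bound $6.89$ in
\cite[Theorem 1.1]{DS1}. They improved it to $2\voct=7.32\ldots$ in \cite{DS2},
and to our knowledge that was the best bound available.

Frigerio, Martelli and Petronio \cite{FMP} enumerated by computer the manifolds
with geodesic boundary that can be built from at most four tetrahedra. As is
observed in the introduction of \cite{DS2}, their census begins with eight
manifolds of volume $6.45\ldots$ and six of volume $7.1075\ldots$, and its next
volume is $7.33\ldots>2\voct$. Theorem \ref{small} shows that nothing is missing
from this part of the list.

\begin{corollary}\label{census}
The three smallest volumes of compact, orientable hyperbolic $3$-manifolds with
non-empty totally geodesic boundary are $6.45\ldots$, $7.1075\ldots$ and
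$7.33\ldots$. Exactly fourteen such manifolds have volume at most $2\voct$.
\end{corollary}

Thus the hypothesis on Heegaard genus can be deleted from \cite[Theorem 1.1]{DS1}
at the cost of exactly eight exceptions, and from its improvement in \cite{DS2}
at the cost of exactly fourteen. The corollary depends on the computations of
\cite{FMP}. The three theorems do not: their numerical content consists of values
of elementary functions at points listed in the text.

We have not found the optimal constants in Theorems \ref{five} and \ref{four}.
For the latter the gap is moderate. The census contains a manifold with first
homology $\ZZ^2\oplus\ZZ_2\oplus\ZZ_2$. It must be compact with boundary of genus
$2$, so by the tables of \cite{FMP} its volume is less than $10.293$, and its
Heegaard genus is at least $4$.

The volume estimates of \cite{KM,DS1,DS2} come from embedding a collar of
$\partial N$ and one or two solids of revolution. We instead let the collar grow
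until it fills $N$. In Proposition \ref{formula} we prove an identity
\[
\vol(N)=2\pi\int_0^\infty m(h)\,dh,
\]
in which $m(h)$ is $-\frac12\chi$ of the surface at distance $h$ from
$\partial N$, plus a non-negative term for each corner of that surface. The
growing collar absorbs the cells of Kojima's canonical decomposition \cite{Ko}
one after another. If $\Hg(N)$ is large, then several edges must be absorbed well
before any face that contains them, and each raises $m$ by $1$ in the meantime.

Several ingredients are borrowed. The resulting filtration is a hyperbolic
analogue of the alpha complex of a union of balls \cite{Ed}. The Euclidean
structure on its cells goes back to Epstein--Penner \cite{EP}. The use of handle
structures with toral complement comes from the Mom technology of
Gabai--Meyerhoff--Milley \cite{GMM}, and the attention to $(1,1,1)$ hexagons from
\cite{KM} and \cite{DS1}.

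Section \ref{sec:prelim} describes the cells, and Section \ref{sec:formula} proves
the volume formula. Section \ref{sec:top} is topological. The estimates for large
Heegaard genus occupy Section \ref{sec:genus}. In Section \ref{sec:hex} we show
that a manifold of volume at most $7.34$ is a regular truncated tetrahedron
together with either a second tetrahedron or one of four layered solid tori. The
theorems are deduced in Section \ref{sec:end}.

\section{Geometric preliminaries}\label{sec:prelim}

Throughout, $N$ is a compact, orientable hyperbolic $3$-manifold with non-empty
totally geodesic boundary, and $\tN\subset\HH^3$ is its universal cover. We call
the components of $\partial\tN$ \emph{walls}. As in \cite{KM}, the common
perpendicular of two walls is a \emph{short cut}, and its image in $N$ is a
\emph{return path}. We fix a shortest return path $\lambda_1$, of length $\ell_1$,
and put $c=\cosh(\ell_1/2)$.

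\begin{definition}
A short cut or return path of length $\ell$ has \emph{width}
$w=\cosh(\ell/2)/c\ge1$. A point at distance $h$ from the boundary has
\emph{level} $R=(\cosh h)/c$.
\end{definition}

\begin{para}\label{poles}
In the hyperboloid model each wall $\Pi$ has a \emph{pole} $\bn$. This is the
unit vector with $\langle z,\bn\rangle=\sinh h$, where $h$ is the signed distance
from $z$ to $\Pi$, positive inside $\tN$. If $v$ is the gradient of $h$ at $z$,
then $\bn=-(\sinh h)z+(\cosh h)v$. For walls $\Pi,\Pi'$ at distance $\ell$ we
therefore have
\begin{equation}\label{cosine}
\cosh\ell=-\langle\bn,\bn'\rangle
=\sinh h\sinh h'-\cosh h\cosh h'\,\langle v,v'\rangle .
\end{equation}
When $h=h'$ and $R=(\cosh h)/c$, this says that
\begin{equation}\label{chord}
|Rv-Rv'|=2w,
\end{equation}
where $w$ is the width of the short cut from $\Pi$ to $\Pi'$.

At the midpoint $z$ of this short cut, $\bn+\bn'=-2(\sinh h)z$. Let a third wall
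$\Pi''$ be joined to $\Pi$ and $\Pi'$ by short cuts of widths $w_1$ and $w_2$.
Pairing with its pole shows that
\begin{equation}\label{midpoint}
d(z,\Pi'')-d(z,\Pi)\quad\text{has the sign of}\quad w_1^2+w_2^2-w^2 .
\end{equation}
\end{para}

\begin{lemma}\label{regular}
Suppose that three, respectively four, walls are pairwise at distance $\ell_1$,
and let $z\in\HH^3$ be proportional to the sum of their poles. Then $z$ is
strictly nearer to these walls than to any other, and its level is $2/\sqrt3$,
respectively $\sqrt{3/2}$.
\end{lemma}

\begin{proof}
The point $z$ is at a common distance $h$ from the given walls, and the gradients
$v_i$ sum to zero. So \eqref{chord} gives the stated value of $(\cosh h)/c$. If
another wall had $h'\le h$, we could choose $i$ with $\langle v_i,v'\rangle\ge0$.
Then \eqref{cosine} would give $\cosh\ell\le\sinh^2h<2c^2-1=\cosh\ell_1$.
\end{proof}

\begin{para}\label{kojima}
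The \emph{cut locus} is the image in $N$ of the set of points with more than one
nearest wall. It is a spine of $N$, divided into finitely many compact convex
cells according to the set of nearest walls. Kojima \cite{Ko} showed that the
convex hulls of the corresponding sets of poles, truncated by the walls, form a
decomposition of $N$ into truncated polyhedra which is dual to the cut locus. By
\emph{edges}, \emph{faces} and \emph{$3$-cells} we mean those of this
decomposition that do not lie in $\partial N$. We write $\sigma^*$ for the closed
cell of the cut locus dual to $\sigma$.

Edges are return paths. By \eqref{midpoint}, every return path $e$ of width less
than $\sqrt2$ is an edge, and its midpoint lies in $e^*$. The edges of a face are
always counted with multiplicity. A face with three edges is \emph{triangular},
and it is a \emph{$(1,1,1)$ hexagon} if all three are $\lambda_1$.

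Let $f$ be a face. At a point of $f^*$ of level $R$, the vectors $Rv$ belonging
to the nearest walls are the vertices of a plane Euclidean polygon $P_f$. It is
inscribed in a sphere of radius $R$, and by \eqref{chord} it is independent of the
point, with a side of length $2w(e)$ for each edge $e$ of $f$. Let $1/s_f$ be its
circumradius, and let $2\theta_e$ be the arc of the circumcircle cut off by $e$.
Then
\begin{equation}\label{angles}
1/R\le s_f,\qquad \sin\theta_e=w(e)s_f,\qquad \theta_e\ge\arcsin s_f,\qquad
\textstyle\sum_e\theta_e=\pi .
\end{equation}
In particular $s_f\le\sqrt3/2$. If $s_f>1/\sqrt2$, then $P_f$ is a triangle with
$\theta_e\le\pi-2\arcsin s_f<\pi/2$. So in this case
\begin{equation}\label{acute}
P_f\text{ is acute, and }w(e)^2\le4-4s_f^2\text{ for each edge $e$ of $f$}.
\end{equation}
\end{para}

\begin{definition}
The \emph{birth} $b(\sigma)$ of an edge, face or $3$-cell $\sigma$ is the least
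level of a point of $\sigma^*$. A \emph{first face} of an edge $e$ is a face $f$
of least birth among those containing $e$. The \emph{lifetime} of $e$ is
$\nu(e)=1/b(e)-1/b(f)\ge0$.
\end{definition}

Put $V(u)=u^{-1/2}-\sqrt{1-u/4}$ for $1\le u\le2$, and $V(u)=0$ for $u\ge2$. This
function is convex and non-increasing. For $0<s\le\sqrt3/2$ put
$V_1(s)=V(4-4s^2)$.

\begin{lemma}\label{life}
Let $e$ be an edge.
\begin{enumerate}
\item Either $b(e)=w(e)$, or $\theta_e>\pi/2$ in some first face of $e$.
\item $\nu(e)\ge V(w(e)^2)$.
\item If $e$ lies in a face of birth at most $1/s$, then $\nu(e)\ge V_1(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift to $\tN$. The convex polygon $e^*$ lies in the plane bisecting $e$, and the
level on $e^*$ increases with the distance from the midpoint $z$ of $e$. If
$z\in e^*$ then $b(e)=w(e)$. Otherwise the point of $e^*$ closest to $z$ lies on a
side $f^*$ whose line strictly separates $z$ from the interior of $e^*$. Then
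$b(f)=b(e)$, and a third wall of $f$ is nearer to $z$ than the walls of $e$ are.
By \eqref{midpoint}, $\theta_e>\pi/2$ in $f$. This proves (1).

For (2) we may assume $u=w(e)^2<2$, so that $b(e)=w(e)$. A first face $f$
satisfies $1/b(f)\le s_f\le\sqrt{1-u/4}$, by \eqref{acute} if $s_f>1/\sqrt2$ and
trivially otherwise. For (3) we may assume $s>1/\sqrt2$. Then $w(e)^2\le4-4s^2$ by
\eqref{acute}, and (2) applies.
\end{proof}

\section{Volume from level surfaces}\label{sec:formula}

\begin{para}\label{sub}
A \emph{subcomplex} $K$ is a set of edges, faces and $3$-cells that contains the
edges and faces of each of its members. Let $X(K)$ be a regular neighborhood of
$\partial N\cup K$. The components of the closure of $N-X(K)$ are the
\emph{complementary components} of $K$. They are regular neighborhoods of the
components of $\bigcup_{\sigma\notin K}\sigma^*$. So if $K$ has $E$ edges, $F$
faces and $C$ three-cells, then
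\begin{equation}\label{euler}
\textstyle\sum_W\chi(W)=\chi(N)-E+F-C,
\end{equation}
the sum being over the complementary components.

Each face has two sides. A \emph{side of $W$} is a side of a face of $K$ that is
turned towards $W$. If $K$ has a face then every $W$ has a side, because the
$1$-skeleton of the cut locus is connected. The edges of the sides of $W$ are
matched in pairs on $\partial W$, so their total number is even.
\end{para}

\begin{para}
Call $R$ \emph{regular} if it is not the birth of any cell. The cells of birth
less than $R$ form a subcomplex $K_R$. An edge of $K_R$ is \emph{free} if it lies
in no face of $K_R$. Deleting the free edges leaves a subcomplex $L_R$.

Let $W$ be a complementary component of $L_R$, and let $k(W)$ be the number of
free edges running through $W$. For a face $f$ of $L_R$, inscribe $P_f$ in a
sphere of radius $R$ and let $\Omega_f$ be the solid angle that it subtends at the
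center. Define
\[
\delta(W)=\frac1{4\pi}\sum_{\text{sides of }W}\Omega_f,\qquad
m(W)=k(W)-\chi(W)+\delta(W),\qquad m=\sum_Wm(W).
\]
We regard $m$ as a function of $R$, of $h=\cosh^{-1}(cR)$, or of $s=1/R$.
\end{para}

\begin{proposition}\label{formula}
We have $m(W)\ge k(W)$ for every $W$, and $\vol(N)=2\pi\int_0^\infty m\,dh$.
\end{proposition}

\begin{proof}
Let $Z_h\subset\partial N$ be the set of points whose inward perpendicular travels
at least $h$ before it meets the cut locus, and let $a(h)$ be its area. Then
$\vol(N)=\int a(h)\cosh^2h\,dh$. The set $Z_h$ is the complement of the open disks
centered at the feet of the edges of length $\ell<2h$, with radii $\rho$ given by
$\cosh\rho=\tanh h/\tanh(\ell/2)$. At a regular level it is a surface with corners
bounded by circular arcs. Let $\kappa(h)=\sum\alpha\cosh\rho$ be their total
geodesic curvature, where $\alpha$ is the angle of an arc at its center. Then
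\[
a'(h)=-\sum\alpha\,\frac{d}{dh}\cosh\rho=-\frac{\kappa(h)}{\sinh h\cosh h}.
\]
Since $a$ is continuous and vanishes for large $h$, integration by parts gives
\[
\int_0^\infty(a+\kappa)\,dh=\int_0^\infty a\,(1+\cosh2h)\,dh=2\vol(N).
\]

Fix a regular $R$. The set of points of level at least $R$ deformation retracts
along the perpendiculars to its intersection with the cut locus. For
$\sigma\in K_R$, the points of $\sigma^*$ of level less than $R$ form a non-empty
convex set, so we can retract further, radially in each cell, onto
$\bigcup_{\sigma\notin K_R}\sigma^*$. Passing from $K_R$ to $L_R$ adds a $2$-cell
to this complex for each free edge. Hence the components $W'$ of the set of level
at least $R$ correspond to the complementary components $W$ of $L_R$, and
$\chi(W')=\chi(W)-k(W)$.

The surface $\partial W'$ is assembled from certain components $Z$ of $Z_h$, carried
conformally along the perpendiculars. Let $a(W)$ and $\kappa(W)$ be their
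contributions to $a$ and $\kappa$. They meet along arcs, and along one circle for
each free edge in $W$. Each circle appears twice in $\partial Z_h$, so
$\kappa(W)\ge4\pi k(W)$. The arcs end at vertices, one for each side of $W$. At
the vertex belonging to a side of $f$, the tangent cone of $W'$ is dual to the
cone on $P_f$. So the corner angles $\varphi$ there sum to $2\pi-\Omega_f$. There
are twice as many corners as arcs, and the Gauss--Bonnet theorem gives
\begin{align*}
a(W)+\kappa(W)&=\sum_{\text{corners}}(\pi-\varphi)-2\pi\sum_Z\chi(Z)\\
&=-2\pi\chi(\partial W')+\sum_{\text{vertices}}\Big(2\pi-\sum\varphi\Big)
=4\pi\,m(W).
\end{align*}
Both assertions follow.
\end{proof}

An equilateral triangle of side $2$ inscribed in a sphere of radius $1/s$ subtends
the solid angle $2\pi\tau(s)$, where
\[
\tau(s)=\frac3\pi\arcsin\frac1{2\sqrt{1-s^2}}-\frac12 .
\]
The function $\tau$ is increasing, with $\tau(1/\sqrt2)=1/4$ and
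$\tau(\sqrt3/2)=1$. Its integral is elementary:
\begin{gather*}
T(s):=\int_s^{\sqrt3/2}\tau
=\frac3\pi\Big(I\big(\tfrac{\sqrt3}2\big)-I(s)\Big)
-\frac12\Big(\tfrac{\sqrt3}2-s\Big),\\
I(s)=s\arcsin\frac1{2\sqrt{1-s^2}}-\arcsin\frac s{\sqrt{3-3s^2}}
+\frac12\arcsin\frac{2s}{\sqrt3}.
\end{gather*}

\begin{lemma}\label{solid}
Suppose that $L_R$ is non-empty, and let $W$ be a complementary component. If no
three vertices of $P_f$ form an obtuse triangle, for any side $f$ of $W$, then
$\delta(W)\ge\tau(1/R)$. The hypothesis on $W$ holds whenever $R<\sqrt2$.
\end{lemma}

\begin{proof}
Cut the polygons of the sides of $W$ into triangles along diagonals. By \ref{sub}
the number of triangles is even and positive. So it suffices to show that each
subtends a solid angle $\Omega\ge2\pi\tau(1/R)$. Let its sides be $2\sqrt{u_i}$,
where $u_i\ge1$, and put $r=R^2$. The standard formula
$\cot(\Omega/2)=(1+\sum_{i<j}\langle v_i,v_j\rangle)/|\det(v_1,v_2,v_3)|$ becomes
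\[
\cot\frac\Omega2=\frac{2r-u_1-u_2-u_3}{\sqrt H},\qquad
H=2\sum_{i<j}u_iu_j-\sum_iu_i^2-\frac{4u_1u_2u_3}r .
\]
The derivative with respect to $u_1$ is
$-2(u_2+u_3-u_1)(r-u_2)(r-u_3)/(rH^{3/2})$. Thus shortening a side of a non-obtuse
triangle does not increase $\Omega$, nor does it increase the circumradius. Shorten
the longest side until it equals the middle one, then these two until they equal
the shortest, and then all three to length $2$. The triangle stays non-obtuse
throughout, which proves the inequality. The last assertion follows from
\eqref{acute}.
\end{proof}

\begin{para}\label{excess}
Suppose now that $\chi(N)=-1$, which means that $\partial N$ is connected of genus
$2$. \emph{We assume this until the end of Section \ref{sec:hex}.} Let $k'$ be the
number of free edges of $K_R$ other than $\lambda_1$, so that
\begin{equation}\label{sumlife}
\int_0^1k'\,ds=\sum_{e\ne\lambda_1}\nu(e).
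\end{equation}
No face is born before level $2/\sqrt3$. So $m=1$ for $R<1$, and $m=2+k'$ for
$1<R<2/\sqrt3$. Let $m_0$ be $1$ and $2$ on these two ranges, and $0$ for
$R>2/\sqrt3$. By Proposition \ref{formula}, $m-m_0\ge k'$ at every regular level.
The \emph{excess} of $N$ is
\[
J(N)=\int_0^1(m-m_0)\,ds .
\]
Since $\sqrt{y-1}\le y/2$, we have $dh/dR=c/\sqrt{c^2R^2-1}\ge2/(cR^2)$.
Proposition \ref{formula} therefore gives
\begin{equation}\label{phi}
\frac{\vol(N)}{2\pi}\ge\Phi_{J(N)}(c),\qquad
\Phi_J(c):=2\cosh^{-1}\frac{2c}{\sqrt3}-\cosh^{-1}c+\frac{2J}c .
\end{equation}
\end{para}

\begin{lemma}\label{convert}
For $J=0.1064$, $0.254$ and $0.382$, and for all $c>1$, the quantity
$2\pi\Phi_J(c)$ exceeds $7.34$, $9.1$ and $10.6$ respectively.
\end{lemma}

\begin{proof}
We have $\Phi_J'(c)=2(c^2-\frac34)^{-1/2}-(c^2-1)^{-1/2}-2J/c^2$. The ratio
$(c^2-\frac34)/(c^2-1)$ decreases, and equals $1.625$ at $c^2=1.4$. For
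$c^2\ge1.4$ it follows that $\Phi_J'\ge0.72/c-2J/c^2>0$. For $c^2\le1.4$ it follows
that $\Phi_J''>0$, because $1.625^{3/2}>2$. So it is enough to bound a tangent line
of $\Phi_J$ on $[1,\sqrt{1.4}]$. We use the tangent at the point $c_0$ below.
\[
\begin{array}{lllrll}
J&c_0&\Phi_J(c_0)&\Phi_J'(c_0)&\inf\Phi_J>&2\pi\inf\Phi_J>\\ \hline
0.1064&1.048&1.16928&0.0056&1.1689&7.344\\
0.254&1.062&1.44933&0.0065&1.4488&9.103\\
0.382&1.080&1.68850&-0.0071&1.6877&10.604
\end{array}
\]
The last column gives the lemma.
\end{proof}

\section{Toral subcomplexes}\label{sec:top}

\begin{definition}
A subcomplex $K$ is \emph{toral} if $\chi(W)\ge0$ for each complementary component
$W$. The edges of $K$ \emph{generated} by a given set of its edges are those
reached by repeating the following step: if an edge $e$ occurs exactly once in a
face of $K$, and the other edges of that face are already in the set, add $e$. The
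set \emph{generates $K$} if it generates every edge of $K$.
\end{definition}

The manifold $N$ is irreducible and every torus in it is compressible, so spheres
and tori separate $N$. Since $X(K)$ is connected, a complementary component with
$\chi>0$ is therefore a ball, and one with $\chi=0$ is bounded by a single torus.
The re-embedding argument below is standard; compare \cite[\S1]{GMM}.

\begin{lemma}\label{heegaard}
If a toral subcomplex $K$ is generated by $n$ edges, then $\Hg(N)\le n+2$.
\end{lemma}

\begin{proof}
Let $W$ be a complementary component bounded by a torus. If $\partial W$ compresses
into $W$, then $W$ is a solid torus. Otherwise it has a compressing disk $D$ outside
$W$, and the union of $W$ with a neighborhood of $D$ is a ball. Replace $W$ by a
solid torus whose meridian crosses $\partial D$ once. The union is again a ball, so
the homeomorphism type of $N$ is unchanged. Repeating this, we may assume that all
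complementary components are balls or solid tori.

The manifold $X(K)$ is built on a collar of $\partial N$, with one $i$-handle for
each $i$-cell of $K$. Attach the $n$ generating edges first, to obtain a compression
body $Y$ of genus $n+2$. Each step of the generating process adds a cancelling pair
of handles. So $X(K)$ is obtained from $Y$ by attaching $2$-handles and $3$-handles.
Dually, the closure of $N-Y$ is obtained from balls and solid tori by attaching
$1$-handles, and it is a handlebody.
\end{proof}

The faces of a subcomplex meet $\partial N$ in geodesic arcs, which cut $\partial N$
into \emph{regions}. By Gauss--Bonnet, a region that is a disk has at least three
arcs in its boundary.

\begin{lemma}\label{oneedge}
Let $K$ consist of one edge and $j\ge1$ triangular faces.
\begin{enumerate}
\item A complementary ball has at least four sides. If it has exactly four, then it
is combinatorially a truncated tetrahedron.
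\item If $j=2$, then $K$ is toral, so that $\Hg(N)\le3$.
\item If $j=3$, then some region is a triangle.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be a complementary component with $t$ sides. The regions $Z$ on $\partial W$
have $3t$ boundary arcs in all, and $\chi(\partial W)=\sum\chi(Z)-t/2$. If $W$ is a
ball, then at least $2+t/2$ of them are disks. Hence $3(2+t/2)\le3t$, that is,
$t\ge4$. In case of equality the regions are four triangles. This proves (1).

If $j=2$, the Euler characteristics of the complementary components sum to $0$ by
\eqref{euler}. A ball would use all four sides and so be the only component, which is
impossible. Hence every component has $\chi=0$.

If $j=3$, the arcs form a graph with two vertices and nine edges, so the Euler
characteristics of the regions sum to $5$. At least five regions are disks, and
together they have at most eighteen boundary arcs. One of them has only three.
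\end{proof}

\section{Volume with large Heegaard genus}\label{sec:genus}

For $0<s\le\sqrt3/2$ define
\begin{gather*}
G(s)=\tfrac{\sqrt3}2-s+T\big(\max\{s,1/\sqrt2\}\big),\qquad
\Gamma(s)=\big(\tfrac2{\sqrt3}-1\big)s,\\
U(s)=s\big(\sec(\tfrac12\arcsin s)-1\big)=\sqrt{1+s}-\sqrt{1-s}-s .
\end{gather*}
The last formula makes sense for $s\le1$. Its power series $s^3/8+\cdots$ has
non-negative coefficients, so $U(s)/s^3$ is increasing. We first record the
numerical facts that we need.

\begin{lemma}\label{numbers}
For $0<s\le\sqrt3/2$ we have
\[
G+2U\ge0.266,\quad G+3U\ge0.388,\quad G+2\Gamma+V_1\ge0.3825,\quad G+V_1\ge0.1255 .
\]
For $1/\sqrt2\le s\le\sqrt3/2$ we have $2T+V_1\ge0.112$.
\end{lemma}

\begin{table}[ht]
\[
\begin{array}{l|l|ccccc}
s&T&G+2U&G+3U&G+2\Gamma+V_1&G+V_1&2T+V_1\\ \hline
1/\sqrt2&.0708&.3462&.4045&.4485&.2297&.1417\\
.74&.0618&.3262&.3954&.4201&.1912&.1270\\
.76&.0554&.3149&.3917&.4059&.1708&.1202\\
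.78&.0482&.3045&.3896&.3946&.1532&.1155\\
.80&.0400&.2949&.3893&.3869&.1393&.1134\\
.82&.0305&.2861&.3909&.3838&.1301&.1146\\
.835&.0222&.2801&.3935&.3853&.1269&.1182\\
.85&.0127&.2744&.3972&.3908&.1278&.1245\\
\sqrt3/2&0&.2679&.4019&.4019&.1339&.1339
\end{array}
\]
\caption{Values rounded down.}\label{table}
\end{table}

\begin{proof}
On $(0,1/\sqrt2]$ we have $G'=-1$, $V_1=0$, $3U'<1$ and $2\Gamma'<1$. So the first
four functions decrease there. On $[1/\sqrt2,\sqrt3/2]$ the functions $T$ and $G$ are
concave, and
\[
3U''\le\tfrac34(1-s)^{-3/2}\le\frac{1+2s^2}{2(1-s^2)^{5/2}}=V_1''.
\]
So each of the five functions has second derivative at most $V_1''$, which is
increasing. Between consecutive points $s_1<s_2$ of Table \ref{table}, each is
therefore at least the smaller of its two end values minus
$V_1''(s_2)(s_2-s_1)^2/8$. This correction is less than $0.0013$ on every interval.
\end{proof}

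\begin{proposition}\label{largegenus}
If $\Hg(N)\ge4$ then $J(N)\ge0.254$. If $\Hg(N)\ge5$ then $J(N)\ge0.382$.
\end{proposition}

\begin{proof}
Suppose $\Hg(N)\ge n+2$, where $n$ is $2$ or $3$. The subcomplex $L_R$ is not toral
for $R<2/\sqrt3$, and it is toral for large $R$. Let $1/s$ be the infimum of the
regular levels at which it is toral, and let $L=L_R$ for $R$ slightly greater than
$1/s$. Below, $G$, $U$, $\Gamma$ and $V_1$ are evaluated at this $s$ unless another
argument is shown.

For $2/\sqrt3<R<1/s$ some complementary component of $L_R$ has $\chi\le-1$, so
$m\ge1+k'$. If also $R<\sqrt2$, then $m\ge1+k'+\tau(1/R)$. This follows from Lemma
\ref{solid} when $L_R$ is non-empty, and otherwise from the fact that $\lambda_1$ is
free. By \eqref{sumlife},
\begin{equation}\label{floor}
J(N)\ge G+\Lambda,\qquad\text{where }\Lambda=\sum_{e\ne\lambda_1}\nu(e).
\end{equation}

Let $e_1$ be a shortest edge of $L$, taken to be $\lambda_1$ if $\lambda_1\in L$. For
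$i\ge2$ let $B_i$ be the set of edges of $L$ not generated by $e_1,\dots,e_{i-1}$, and
if it is non-empty let $e_i$ be a shortest member. This yields \emph{generators}
$e_1,\dots,e_g$ of $L$, and $g\ge n$ by Lemma \ref{heegaard}. Call the other edges of
$L$ \emph{ordinary}. Neither they nor $e_2,\dots,e_g$ can be $\lambda_1$. By
construction,
\begin{equation}\label{two}
\text{a face of $L$ with an edge in $B_i$ has at least two, counted with multiplicity.}
\end{equation}
Every first face $f$ of an edge of $L$ belongs to $L$, and so has $s_f\ge s$.

Let $i\ge2$, and let $f$ be any first face of $e_i$. By \eqref{two}, $P_f$ has a second
side at least as long as that of $e_i$. So \eqref{angles} gives
$2\theta_{e_i}\le\pi-\arcsin s_f$. By Lemma \ref{life}(1) we have $b(e_i)=w(e_i)$, and
hence
\begin{equation}\label{unit}
\nu(e_i)=\frac1{w(e_i)}-\frac1{b(f)}\ge s_f(\csc\theta_{e_i}-1)\ge U(s_f)\ge U .
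\end{equation}
If $\Lambda\ge nU$, then \eqref{floor} and Lemma \ref{numbers} finish the proof. By
\eqref{unit} this is so when $g>n$.

We may thus assume that $g=n$. By Lemma \ref{heegaard}, no generator is then generated
by the others. For each $i\ge2$ there are four possibilities for $f$.

\smallskip
\noindent\textbf{Case I: $f$ has at least four edges.} Then
$\theta_{e_i}\le\pi/2-\arcsin s_f$. By convexity of the secant, \eqref{unit} improves to
$\nu(e_i)\ge2U$.

\smallskip
\noindent\textbf{Case II: $f$ is triangular and contains $e_i$ once.} The other two
edges are not both generators, and one of them lies in $B_i$. If that one is a generator
$e_j$, then $j>i$, and by \eqref{two} the remaining edge lies in $B_j\subset B_i$. So in
any event $f$ contains an ordinary edge $y\in B_i$.

Let $f'$ be a first face of $y$, chosen as in Lemma \ref{life}(1) if $b(y)\ne w(y)$, and
measure angles in $f'$. With $\theta=\min\{\theta_y,\pi/2\}$ we have
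$\nu(y)\ge s_{f'}(\csc\theta-1)$. By \eqref{two}, $f'$ has a second edge $z\in B_i$,
possibly another occurrence of $y$. Since $w(e_i)\le w(z)$ and $b(f)\ge b(f')$,
\[
\nu(e_i)\ge1/w(z)-s_{f'}=s_{f'}(\csc\theta_z-1).
\]
Now $\theta+\theta_z\le\pi-\arcsin s_{f'}$, and the cosecant is convex on $(0,\pi)$.
Therefore $\nu(e_i)+\nu(y)\ge2U(s_{f'})\ge2U$.

\smallskip
\noindent\textbf{Case III: the edges of $f$ are $e_i,e_i,y$, with $y\ne e_i$.} Then $y$
is ordinary, and $\theta_{e_i}=(\pi-\theta_y)/2$. With $w=w(y)$ we get
$\nu(e_i)\ge U(ws_f)/w\ge w^2U$.

\smallskip
\noindent\textbf{Case IV: the edges of $f$ are $e_i,e_i,e_i$.} Then
$\theta_{e_i}=\pi/3$, and $\nu(e_i)\ge\Gamma$.

\smallskip
If Case I or II occurs for some $i$, then $\Lambda\ge nU$ and we are done. So suppose that
only Cases III and IV occur.

We claim that $L$ has an ordinary edge if $s>1/\sqrt2$. Indeed, all faces of $L$ are then
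triangular. If all edges were generators, no edge could occur exactly once in a face, so
each face would have three equal edges. By Lemma \ref{oneedge}(2) no edge lies in two such
faces. Thus $F\le E$, and \eqref{euler} contradicts the fact that $L$ is toral.

Let $x$ be a shortest ordinary edge, and put $u=w(x)^2$ and $\nu=\nu(x)$. If there is none,
put $u=\infty$ and $\nu=0$. By the claim and Lemma \ref{life},
\[
\nu\ge\max\{V(u),V_1\},\qquad \Lambda\ge(n-1)\mu+\nu,\qquad\text{where }
\mu=\min\{uU,\Gamma\}.
\]
We next show that
\begin{equation}\label{three}
G+2\mu+\nu\ge0.3825 .
\end{equation}
If $\mu=\Gamma$, this is contained in Lemma \ref{numbers}. Suppose that $\mu=uU$. The tangent
to $V$ at $1.2$ gives $V(u)\ge0.1224-0.231(u-1)$, whence $V(u)\ge0.12\,(3-2u)$ for
$1\le u\le3/2$. With $U_*=\min\{U,0.12\}$, it follows for all $u\ge1$ that
\[
2uU+V(u)\ge2uU+(3-2u)U_*\ge2U+U_* .
\]
The first two inequalities of Lemma \ref{numbers} now give \eqref{three}.

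For $n=3$, \eqref{floor} and \eqref{three} give the result. For $n=2$ they give
\[
J(N)\ge\tfrac12(G+2\mu+\nu)+\tfrac12(G+V_1)\ge\tfrac12(0.3825+0.1255)=0.254 .\qedhere
\]
\end{proof}

\section{Counting $(1,1,1)$ hexagons}\label{sec:hex}

In this section nothing is assumed about $\Hg(N)$. By Lemma \ref{regular}, every $(1,1,1)$
hexagon has birth $2/\sqrt3$.

\begin{proposition}\label{few}
If $N$ has at most two $(1,1,1)$ hexagons, then $J(N)\ge0.112$.
\end{proposition}

\begin{proof}
Let $j\le2$ be their number, and let $1/s$ be the least of $\sqrt2$ and the births of all other
faces. For $2/\sqrt3<R<1/s$ the faces of $L_R$ are these $j$ hexagons. It has no $3$-cell, by the
proof of Lemma \ref{oneedge}. So \eqref{euler} gives
\[
m=k'+2-j+j\,\tau(1/R)\ge k'+2\tau(1/R).
\]
If $s>1/\sqrt2$, then some triangular face of birth $1/s$ has an edge $e\ne\lambda_1$, and
$\nu(e)\ge V_1(s)$ by Lemma \ref{life}(3). Hence $J(N)\ge2T(s)+V_1(s)$ in all cases, and Lemma
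\ref{numbers} applies.
\end{proof}

\begin{proposition}\label{many}
If $N$ has at least three $(1,1,1)$ hexagons, then some $3$-cell $\Delta$ is a regular truncated
tetrahedron all of whose edges are $\lambda_1$. Let $Q$ be obtained by cutting $N$ along the faces
of $\Delta$ and discarding $\Delta$. Then one of the following holds.
\begin{enumerate}
\item $Q$ is a truncated tetrahedron.
\item $Q$ is a solid torus whose universal cover is a convex set $\tQ\subset\tN$. Its boundary
consists of two $(1,1,1)$ hexagons and a disk in $\partial N$, in the pattern of a one-vertex
triangulation of the torus with the vertex truncated.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{oneedge}(3) provides a triangular region. A lift of it exhibits four walls that are
pairwise joined by lifts of $\lambda_1$, and by Lemma \ref{regular} they span a $3$-cell $\Delta$.
Let $F$ be the number of distinct faces of $\Delta$ in $N$. The complementary components of the
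subcomplex carried by $\Delta$ have $2F-4$ sides in all, and their Euler characteristics sum to
$F-3$. This excludes $F=2$. If $F=4$ there is a complementary ball, and Lemma \ref{oneedge}(1) gives
alternative (1).

Suppose $F=3$. There are two sides, belonging to different faces. So $Q$ is connected and
$\partial Q$ is a torus. The dihedral angle $\theta$ of $\Delta$ satisfies
$\cosh\ell_1=\cos\theta/(2\cos\theta-1)$. By \cite[Corollary 3.5]{KM} (see also \cite[\S2]{DS1}) we
have $\cosh\ell_1\ge(3+\sqrt3)/4$, that is, $\theta\ge\pi/6$. The three dihedral angles of $Q$ along
$\lambda_1$ sum to $2\pi-6\theta\le\pi$, and its other dihedral angles are right. Thus $Q$ is locally
convex, its universal cover embeds as a convex set $\tQ$, and $\pi_1(Q)$ injects into $\pi_1(N)$. As
$\pi_1(N)$ contains no $\ZZ^2$, the irreducible manifold $Q$ is a solid torus. Let $\gamma$ generate
its fundamental group.

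The Euler characteristics of the regions on $\partial Q$ sum to $1$. Two triangles glue to a torus with
one vertex, or to a sphere with vertices of valence $(2,2,2)$ or $(1,1,4)$. The torus gives alternative
(2). The pattern $(2,2,2)$ admits no disk region, so it is impossible. In the pattern $(1,1,4)$ the
regions are a disk, and an annulus joining the two vertices of valence $1$. Each lift of the annulus to
$\tQ$ is invariant under a power of $\gamma$, so they all lie in the one wall containing the axis of
$\gamma$. The two sides share the edge opposite their vertices of valence $1$. Lifts of them that meet
along a lift of this edge would then join the same three walls, although they come from different faces.
This excludes the last pattern.
\end{proof}

The manifolds in alternative (2) are Dehn fillings of the one-cusped manifold of volume $7.79\ldots$
studied in \cite{FMPfill}. We must bound the filling slope when the volume is small.

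\begin{para}\label{torus}
Assume alternative (2). The walls meeting $\tQ$ are the distinct walls $\Pi_i=\gamma^i\Pi_0$, for
$i\in\ZZ$. The lifts of $\lambda_1$ in $\tQ$ join $\Pi_j$ to $\Pi_{j+i}$ for
\[
i\in S=\{\pm p,\pm q,\pm n\},\qquad n=p+q,
\]
where $p$ and $q$ are coprime. We may take $0<p<q$, since a short cut joins two distinct walls and is
determined by them.

The axis of $\gamma$ lies in the convex set $\tQ$. It lies in the interior, since the faces of $\tQ$ are
compact. Let $h_0$ be its distance from $\Pi_0$, and let $\gamma$ have translation length $l$ and rotation
angle $\phi$. In suitable coordinates the pole of $\Pi_i$ is
\[
-(\sinh h_0\cosh il,\ \sinh h_0\sinh il,\ \cosh h_0\cos i\phi,\ \cosh h_0\sin i\phi).
\]
Put $D=(\cosh^2h_0)/c^2$ and $D'=(\sinh^2h_0)/c^2$, so that $D-1<D'<D$. The squared width of the short cut
from $\Pi_0$ to $\Pi_i$ is
\[
u_i=X_i+Y_i,\qquad X_i=D'\sinh^2(il/2),\qquad Y_i=D\sin^2(i\phi/2).
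\]
Thus $u_i=1$ for $i\in S$. The addition formulas give
\begin{equation}\label{parallelogram}
u_{i+j}+u_{i-j}=2u_i+2u_j+4X_iX_j/D'-4Y_iY_j/D .
\end{equation}
\end{para}

\begin{lemma}\label{lattice}
Suppose $n\ge6$. Then $D>3.35$, and $u_{2i}>2.8$ for $i\in S$. If $i$, $j$ and $i+j$ lie in $S$, then
$u_{i-j}\ge2.44$.
\end{lemma}

\begin{proof}
Consider the triangle spanned by the three poles of a hexagon in $\partial\tQ$. The last two coordinates
never vanish together on it, for such a point would be timelike and would represent a point of the hexagon on
the axis. For $i=p,q,n$, let $\phi_i\in(-\pi,\pi)$ be the angle through which the segment joining the poles of
$\Pi_0$ and $\Pi_i$ turns about the axis. Then $\phi_n=\phi_p+\phi_q$. A meridian of $\partial\tQ$ winds once
around the axis, so $|q\phi_p-p\phi_q|=2\pi$.

Since $X_p<X_q<X_n$, we have $|\phi_p|>|\phi_q|>|\phi_n|$. So $\phi_p$ and $\phi_q$ have opposite signs. With
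$\alpha=|\phi_p|/2$ and $\beta=|\phi_q|/2$, and using $q\ge4$, we obtain
\[
q\alpha+p\beta=\pi,\qquad \alpha/2<\beta<\alpha<\pi/4 .
\]
Convexity of $\sinh$ gives $X_i\le(i/n)^2X_n$, so $Y_i\ge1-i^2/n^2$ for $i=p,q$. Hence
\[
\pi\ge q\arcsin\sqrt{\frac{1-p^2/n^2}D}+p\arcsin\sqrt{\frac{1-q^2/n^2}D}.
\]
The right side decreases in $D$. For $(p,q)=(1,5)$ and $D=3.35$ it exceeds $3.15$. For $D=4$ and
$(p,q)=(1,6)$, $(2,5)$, $(3,4)$, $(3,5)$ it exceeds $3.36$, $3.21$, $3.143$, $3.6$ respectively. For $D=4$ and
all other pairs with $n\ge7$ it is at least $(n-pq/n)/2>\pi$. Thus $D>3.35$ if $n=6$, and $D>4$ if $n\ge7$. By
\eqref{parallelogram}, $u_{2i}\ge4-4/D>2.8$ for $i\in S$.

If $i,j,i+j\in S$, then \eqref{parallelogram} gives
\begin{equation}\label{flip}
u_{i-j}\ge3-\frac{4(1-X_i-X_j)}D\ge3-\frac{4(1-X_p-X_q)}D .
\end{equation}
Put $\epsilon=(q-p)/n$ and $t=nl/2$, so that $\sinh^2t<1/(D-1)$. We have
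\[
D\sin(\alpha-\beta)\sin(\alpha+\beta)=Y_p-Y_q=X_q-X_p=D'\sinh t\sinh\epsilon t\le\epsilon X_n .
\]
Also $\sin(\alpha+\beta)\ge\sin(3\alpha/2)\ge1.3\sin\alpha$. Therefore
\begin{equation}\label{Yn}
1-X_n=D\sin^2(\alpha-\beta)\le\frac{\epsilon^2X_n^2}{1.69\,Y_p}.
\end{equation}

Suppose $n\ge7$. Since $Y_p\ge3/4$, \eqref{Yn} gives $(1+\epsilon^2)X_n\ge1$. Since $\sinh^2t<1/3$, we have
$(t/\sinh t)^2>0.9$. So
\[
X_p+X_q\ge\Big(\frac t{\sinh t}\Big)^2\,\frac{p^2+q^2}{n^2}\,X_n\ge0.45\,(1+\epsilon^2)X_n\ge0.45,
\]
and \eqref{flip} gives $u_{i-j}\ge2.45$.

If $n=6$, then $\epsilon=2/3$ and $Y_p\ge35/36$. Now \eqref{Yn} reads $1-X_6\le0.271X_6^2$, so $X_6>0.81$. Since
$t<0.614$, we have $X_5/X_6=\sinh^2(5t/6)/\sinh^2t>0.66$. Thus $X_5>0.534$, and \eqref{flip} gives $u_{i-j}>2.44$.
\end{proof}

\begin{proposition}\label{long}
In the situation of \ref{torus}, if $n\ge6$ then $J(N)\ge0.1064$.
\end{proposition}

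\begin{proof}
A $(1,1,1)$ hexagon in $\tN$ is the union of three pentagons. Each is spanned by the center, the midpoints of two
edges, and the feet of these edges on their common wall. By Lemma \ref{regular} and \eqref{midpoint}, these five
points are strictly nearer to that wall than to any wall not meeting the hexagon. By convexity the same is true of the
whole pentagon. So a shortest path from a point of $\tQ$ to $\partial\tN$ must end on one of the $\Pi_i$. Hence the core
geodesic of $Q$ has level at least $\sqrt D>5/3$ everywhere. For $2/\sqrt3<R<5/3$ it follows that $L_R$ has a
complementary component $W\subset Q$ which is not simply connected, and so has $\chi(W)\le0$.

Let $u$ be the least of $16/9$ and the squared widths of the edges other than $\lambda_1$. We claim that $W$ satisfies
the hypothesis of Lemma \ref{solid} when $R^2<1+u$. Suppose not, and lift the offending side $f$ to $\tQ$. Three of its
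walls are joined by short cuts with squared widths $x_1,x_2,x$, where
\[
x_1+x_2<x\le R^2<1+u\le25/9 .
\]
Then $x_1,x_2<u<2$. So the first two short cuts are edges of $f$, and are lifts of $\lambda_1$. We may therefore take
the three walls to be $\Pi_0,\Pi_i,\Pi_j$, with $i,j\in S$ and $x=u_{i-j}>2$. For distinct $i,j\in S$, either $i-j\in S$,
or $j=-i$, or $i+j\in S$. By Lemma \ref{lattice} only the last is possible here, and $x\ge2.44$.

Consider the points equidistant from $\Pi_i$ and $\Pi_j$ and no nearer to $\Pi_0$ or $\Pi_{i+j}$. They form a convex
set containing $f^*$, invariant under the reflection that exchanges $\Pi_0$ and $\Pi_{i+j}$. By \eqref{midpoint} it omits
the midpoint of the short cut from $\Pi_i$ to $\Pi_j$. So its unique point nearest to $\Pi_i$ is fixed by the reflection
and lies on its frontier, and hence is equidistant from all four walls. By \eqref{chord}, $b(f)$ is then at least the
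circumradius of a Euclidean tetrahedron with five edges of length $2$ and one of length $2\sqrt x$. Thus
\[
R^2\ge\frac{4-x}{3-x}\ge\frac{1.56}{0.56}>\frac{25}9 .
\]
This contradiction proves the claim.

It follows that $m\ge k'+\tau(1/R)$ for $4/3<R^2<1+u$. For $4/3<R^2<3/2$, the cell $\Delta$ is a further complementary
component, and it adds $2\tau(1/R)-1$. If $u<16/9$, then by Lemma \ref{life}(2) some edge other than $\lambda_1$ has
lifetime at least
\[
V(u)\ge\frac{(2-u)^2}{8\sqrt u}\ge\frac1{12}\Big(\frac{16}9-u\Big)\ge T(3/5)-T\big((1+u)^{-1/2}\big).
\]
For the last step we used $\tau\le1/4$ on the range in question and $|\frac d{du}(1+u)^{-1/2}|<1/5$. So in all cases
\[
J(N)\ge T(3/5)+2T\big(\sqrt{2/3}\big)-\Big(\tfrac{\sqrt3}2-\sqrt{2/3}\Big)
>0.09140+0.06459-0.04953>0.1064 .\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec:end}

We no longer assume that $\chi(N)=-1$. The next lemma disposes of all other boundaries.

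\begin{lemma}\label{other}
If $\chi(N)\le-2$, then $\vol(N)>9.1$.
\end{lemma}

\begin{proof}
For $R<2/\sqrt3$ the subcomplex $L_R$ is empty, so $m\ge m_0+1$. The extra unit contributes
$\cosh^{-1}(2c/\sqrt3)>0.549>2(0.254)/c$ to $\int m\,dh$. Thus $\vol(N)\ge2\pi\Phi_{0.254}(c)$ by Proposition \ref{formula},
and Lemma \ref{convert} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{five}]
By Proposition \ref{largegenus}, $J(N)\ge0.382$. So $\vol(N)>10.6$ by \eqref{phi} and Lemma \ref{convert}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
By Lemma \ref{other} we may assume that $\chi(N)=-1$. Then $J(N)\ge0.254$ by Proposition \ref{largegenus}, and
$\vol(N)>9.1$ by \eqref{phi} and Lemma \ref{convert}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
By Lemma \ref{other} we have $\chi(N)=-1$, and by \eqref{phi} and Lemma \ref{convert} we have $J(N)<0.1064$. Proposition
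\ref{few} shows that $N$ has at least three $(1,1,1)$ hexagons, so Proposition \ref{many} applies. In its first alternative,
$N$ has an ideal triangulation with two tetrahedra.

In the second, Proposition \ref{long} gives $n\le5$. So $(p,q,n)$ is one of $(1,2,3)$, $(1,3,4)$, $(2,3,5)$ and $(1,4,5)$.
These are the intersection numbers of a meridian of $Q$ with the three edges on $\partial Q$. In these four cases the
one-vertex triangulation of the torus extends to a layered triangulation of the solid torus with no further vertex, having
one, two, two and three tetrahedra respectively \cite{JR}. Truncating the vertex and adjoining $\Delta$ gives an ideal
triangulation of $N$ with at most four tetrahedra.
\end{proof}

\begin{proof}[Proof of Corollary \ref{census}]
By Theorem \ref{small}, every such manifold of volume at most $7.34$ belongs to the census \cite{FMP}, whose smallest volumes
and their multiplicities were recalled in the introduction.
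\end{proof}

\end{document}
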